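\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bfm}{\mathbf{m}}
\newcommand{\mcP}{\mathcal{P}}
\newcommand{\mcM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Reconstruction of a polynomial map of degree $n$ from the multipliers of $n$ periodic orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The multipliers of any $n-1$ distinct periodic orbits are known to be algebraically independent on the space of polynomials of degree $n$. We prove that the multipliers of any $n$ distinct periodic orbits, not all of them fixed points, determine a generic polynomial up to conjugacy, together with the orbits and their periods. We also prove that the multipliers of at most $n-2$ orbits define a map with irreducible general fibers. Both bounds are sharp.
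\end{abstract}

\section{Introduction}
Up to affine conjugacy, a polynomial of degree $n$ depends on $n-1$ parameters, and the multiplier of a periodic orbit is an algebraic function of these parameters. Extending a result of Zarhin~\cite{Za}, Gorbovickis~\cite{Go16} proved that the multipliers of any $n-1$ distinct orbits are algebraically independent. Thus the field generated by $k$ multipliers always has the largest possible transcendence degree, and $n-1$ multipliers determine a generic polynomial up to finitely many choices. In this paper we show that one more multiplier removes the ambiguity, whatever the periods are. The only exception is the collection of all $n$ fixed points. Apart from this exception, for every $k\ne n-1$ the field generated by $k$ multipliers is algebraically closed in the function field of the moduli space with these $k$ orbits marked.

The earlier uniqueness theorems use many more multipliers. Ji and Xie~\cite{JX}, sharpening a finiteness theorem of McMullen~\cite{Mc}, showed that a generic polynomial or rational map is determined by the multipliers of \emph{all} its periodic orbits. Huguin~\cite{Hu} proved that for polynomials it suffices to take all $n(n+1)/2$ orbits of periods $1$ and $2$, and Zhang~\cite{Zh} proved that these two periods also suffice for rational maps. We need only $n$ orbits, and their periods are arbitrary. Irreducibility of the general fiber was proved by Ingram~\cite[Proposition~6]{In} for one orbit of a cubic polynomial. The independence theorem itself has been extended to rational maps~\cite{Go15,Go26} and, with a restriction on the periods, to several variables~\cite{GT}. These extensions concern the transcendence degree only.

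Our proof goes by induction on the degree. We let a polynomial degenerate to one of degree $n-1$ so that exactly one of the $n$ multipliers tends to infinity. Any other polynomial with the same multipliers must degenerate too. A count of its critical points, combined with the inductive assumption, shows that it has the same limit. Finally, the $n-1$ bounded multipliers are local coordinates near this limit, so the two polynomials coincide. Induction on the degree by means of a degeneration was used in~\cite{Go26} to prove independence, and a different degeneration was combined with Hensel's lemma in~\cite{Zh} to prove uniqueness.

\subsection{Polynomials with marked periodic orbits}
Let $\mcP^n$, $n\ge2$, be the space of monic centered polynomials $z^n+a_{n-2}z^{n-2}+\dots+a_0$. Periods are always exact periods, and the fixed point at infinity is never counted. We write $\lambda(O)$ for the multiplier of a periodic orbit $O$.

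\begin{definition}
Let $\bfm=(m_1,\dots,m_k)$. By $M^n_\bfm\subset\mcP^n\times\bbC^k$ we denote the closure of the set of all $(p,z_1,\dots,z_k)$ such that the points $z_i$ lie in distinct periodic orbits of $p$ with periods $m_i$ and with multipliers different from $1$. We only consider vectors $\bfm$ for which this set is nonempty. The \emph{marked moduli space} $\mcM^n_\bfm$ is the quotient of $M^n_\bfm$ by the finite group generated by the conjugacies $z\mapsto\omega z$, $\omega^{n-1}=1$, and the substitutions $z_i\mapsto p(z_i)$.
\end{definition}

The \emph{multiplier map} $\Lambda=(\lambda_1,\dots,\lambda_k)\colon M^n_\bfm\to\bbC^k$ is given by $\lambda_i=(p^{\circ m_i})'(z_i)$. It descends to $\mcM^n_\bfm$. We will use the main results of~\cite{Go16}.

\begin{theorem}[Gorbovickis]\label{old_th}
The variety $M^n_\bfm$ is irreducible. If $k\le n-1$, then it is nonempty for every $\bfm$, and $\lambda_1,\dots,\lambda_k$ are algebraically independent over $\bbC$.
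\end{theorem}

\begin{definition}
A polynomial of degree $n$ over an algebraically closed field of characteristic zero is \emph{generic} if it is affinely conjugate to a monic centered polynomial whose coefficients $a_0,\dots,a_{n-2}$ are algebraically independent over $\bbQ$.
\end{definition}

\subsection{The fibers of the multiplier map}
Our main result is the following. Notice that nothing is assumed about the periods of the orbits of $h$.

\begin{theorem}\label{main_th}
Let $f\in\bbC[z]$ be a generic polynomial of degree $n\ge2$, and let $O_1,\dots,O_n$ be distinct periodic orbits of $f$, not all of period $1$. Suppose that a polynomial $h$ with $2\le\deg h\le n$ has distinct periodic orbits $O_1',\dots,O_n'$ with $\lambda(O_i')=\lambda(O_i)$ for all $i$. Then there is an affine map that conjugates $f$ to $h$ and sends each $O_i$ to $O_i'$.
\end{theorem}

For an arbitrary number of orbits we obtain this strengthening of Theorem~\ref{old_th}.

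\begin{theorem}\label{fiber_th}
Let $n\ge2$ and $\bfm=(m_1,\dots,m_k)$.

(i) If $k\le n-2$, then $\Lambda\colon M^n_\bfm\to\bbC^k$ is dominant and its general fiber is irreducible.

(ii) If $k=n-1\ge2$ and $\bfm\ne(1,\dots,1)$, then $\Lambda\colon\mcM^n_\bfm\to\bbC^k$ is dominant of degree greater than one.

(iii) If $k\ge n$ and $\bfm\ne(1,\dots,1)$, then $\Lambda$ maps $\mcM^n_\bfm$ birationally onto the closure of its image. That is, $\bbC(\mcM^n_\bfm)=\bbC(\lambda_1,\dots,\lambda_k)$.
\end{theorem}

In particular, any single period other than $1$ is enough to recover a polynomial.

\begin{corollary}\label{period_cor}
For all $n,m\ge2$ there is a nonempty Zariski open set $U\subset\mcP^n$ such that every $f\in U$ is determined up to conjugacy, among all polynomials of degree $n$, by the multiset of multipliers of its orbits of period $m$.
\end{corollary}

\begin{remark}
Part~(ii) shows that the bounds on $k$ in (i) and (iii) are sharp. The condition $\bfm\neq(1,\dots,1)$ in (iii) is necessary for $n\ge4$: by a theorem of Fujimura~\cite{Fu}, the fixed point multipliers of a generic polynomial are shared by exactly $(n-2)!$ conjugacy classes. It is natural to ask whether any $2n-1$ multipliers, at most $n$ of them at fixed points, determine a generic rational map of degree $n$. We do not prove this: Section~\ref{red_sec} is specific to polynomials.
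\end{remark}

\section{The strategy of the proof}
From now on $K$ is an algebraically closed field of characteristic zero.

\begin{remark}\label{gen_rem}
The variety $M^n_\bfm$ is irreducible, defined over $\bbQ$ and finite over $\mcP^n$. Hence each of its $K$-points lying over a generic polynomial is a generic point over $\bbQ$, and any two such points are related by an automorphism of $K$. In proving an algebraic statement about a generic polynomial with marked orbits, we may therefore choose both the generic polynomial and the orbits of the given periods as we like. By Theorem~\ref{old_th}, the multipliers of any $n-1$ distinct orbits of a generic polynomial are algebraically independent over $\bbQ$.

Like $z^n$, a generic polynomial has as many orbits of period $m$ as there are aperiodic cyclic words of length $m$ in $n$ letters. This number increases strictly with $n$, and it is at least $n$ unless $n=m=2$.
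\end{remark}

In a degenerating family, an orbit with bounded multiplier may visit several regions, each of which has to be rescaled separately. For this reason the induction is carried out in a larger class of maps.

\begin{definition}
A \emph{chain of length} $\ell$ is a map $h(j,z)=(j+1,h_j(z))$ of $(\bbZ/\ell\bbZ)\times K$ to itself, where the $h_j$ are nonconstant polynomials, not all linear. Its \emph{weight} is $\kappa(h)=\sum_j(\deg h_j-1)$, and its \emph{return polynomial} is $h_{\ell-1}\circ\dots\circ h_0$.
\end{definition}

A chain of length one is just a polynomial. Orbits of period $m$ of a chain correspond to orbits of period $m/\ell$ of its return polynomial, with the same multipliers.

\begin{remark}\label{weight_rem}
One can choose affine coordinates on the $\ell$ lines so that all $h_j$ are monic and centered, the linear ones being equal to $z$. Indeed, put the origin of the $j$-th line at the barycenter of the critical points of $h_j$ or, if $h_j$ is linear, at the preimage of the next origin. The scales can then be adjusted because $\prod\deg h_j\ge2$. This leaves $\kappa(h)$ coefficients. Hence the multipliers of $h$ generate a field of transcendence degree at most $\kappa(h)$ over $\bbQ$.
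\end{remark}

The following lemma, proved in Section~\ref{ind_sec}, is the core of the paper.

\begin{lemma}\label{key_l}
Let $f\in K[z]$ be generic of degree $n\ge2$, and let $O_1,\dots,O_n$ be distinct periodic orbits of $f$ whose largest period is $m\ge2$. Suppose that a chain $h$ of weight at most $n-1$ has periodic orbits $O_1',\dots,O_n'$ of periods at most $m$ with $\lambda(O_i')=\lambda(O_i)$. Then $h$ has length one, and an affine map conjugates $f$ to $h$ and sends each $O_i$ to $O_i'$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{main_th}]
The numbers $\lambda(O_i')$ generate a field of transcendence degree $n-1$, so $h$ is also generic of degree $n$. Exchanging $f$ and $h$ if necessary, we may assume that the largest of all $2n$ periods is attained by an orbit of $f$. Then Lemma~\ref{key_l} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{fiber_th}(iii)]
Assume $m_1>1$. Let $x\in M^n_\bfm$ be generic over $\bbQ$ and let $\Lambda(y)=\Lambda(x)$. Comparing transcendence degrees, we see that $y$ is generic as well. For each $j\ge n$, apply Theorem~\ref{main_th} to the orbits numbered $1,\dots,n-1,j$. The resulting conjugacies coincide, since a generic polynomial commutes with no nontrivial affine map. Thus $x$ and $y$ have the same image in $\mcM^n_\bfm$. As $\Lambda$ is defined over $\bbQ$, it has degree one onto its image.
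\end{proof}

\begin{proof}[Proof of Corollary~\ref{period_cor}]
The orbit of period $2$ of $z^2+c$ has multiplier $4c+4$. In all other cases there are at least $n$ orbits of period $m$. The set of $f\in\mcP^n$ for which the conclusion fails is constructible and defined over $\bbQ$. By Theorem~\ref{main_th} it contains no generic polynomial, so it is not Zariski dense.
\end{proof}

Parts (ii) and (i) of Theorem~\ref{fiber_th} are proved in Sections~\ref{ind_sec} and~\ref{irr_sec}.

\section{The Jacobian at the boundary}\label{jac_sec}
For $d\ge2$ and $a=(a_0,\dots,a_{d-2})$, consider the family
\begin{equation}\label{family}
f_{a,\eps}(z)=\eps z^{d+1}+z^d+a_{d-2}z^{d-2}+\dots+a_0 .
\end{equation}
It has $d$ parameters, and its degree drops at $\eps=0$.

\begin{lemma}\label{jac_l}
Let $g=f_{a,0}$ be generic of degree $d$. Take $d$ distinct periodic orbits of $g$, not all of period $1$, and continue them to the family~(\ref{family}). Then their multipliers satisfy
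$$
\det\frac{\partial(\lambda_1,\dots,\lambda_d)}{\partial(a_0,\dots,a_{d-2},\eps)}(a,0)\ne0 .
$$
\end{lemma}

\begin{proof}
The determinant is a rational function on the irreducible variety $M^d_\bfm$, defined over $\bbQ$. It is therefore enough to find one complex polynomial $g\in\mcP^d$ with orbits of the given periods, with multipliers different from $1$, for which it does not vanish. With one exception we take $g=z^d$ and follow the method of~\cite{Go16}.

Let $O\ne\{0\}$ be an orbit of period $m$ of $z^d$. For any integer $j\ge0$, the derivative of its multiplier with respect to the coefficient of $z^j$ equals
\begin{equation}\label{deriv}
(j-d)\,d^{m-1}\sum_{x\in O}x^{j-d};
\end{equation}
see~\cite[Lemma~3.1]{Go16} and, for arbitrary $j$,~\cite[Section~4]{Go15}. Since $\sum_O x^{-d}=\sum_O x^{-1}$, after rescaling rows and columns and permuting columns, the row of $O$ becomes
$$
V(O)=\Big(\sum_{x\in O}x^e\Big)_{e\in E},\qquad E=\{-(d-1),\dots,-1,\ 1\}.
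$$
The vectors of the $d-1$ nonzero fixed points are independent, because they contain a Vandermonde matrix. We claim that \emph{the vectors of the orbits of period $m$ span $\bbC^d$ if $m\ge3$, or if $m=2$ and $d\ge4$}. If they do not, then for some coefficients $\gamma_e$, not all zero, the function
$$
L(x)=\sum_{e\in E}\gamma_e\sum_{i=0}^{m-1}x^{ed^i}
$$
vanishes at all points of period $m$. At these points only the exponents modulo $d^m-1$ matter.

Case (1): $m\ge3$, $d\ge3$. Replace the exponent $-(d-1)d^{m-1}$ by the congruent exponent $d^{m-1}-1$. All exponents are now distinct integers between $-(d-2)d^{m-1}$ and $d^{m-1}$. We get a nonzero Laurent polynomial with at most $d^m-d^{m-1}$ nonzero roots. But the number of points of period $m$ is at least $d^m-\sum_{1\le r\le m/2}d^r>d^m-d^{m-1}$.

Case (2): $m=2$, $d\ge4$. On the roots of unity of order dividing $d^2-1$ we have $x^{d-1}L(x)=L(x)$. So the coefficients of $L$, indexed by exponents modulo $d^2-1$, are periodic with period $d-1$. The $2d$ exponents $e,ed$ are distinct modulo $d^2-1$, so some coefficient is nonzero. Hence some class modulo $d-1$ contains $d+1\ge5$ of these exponents. But each class contains at most four.

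Case (3): $m\ge3$, $d=2$. Put $\theta_r=2\pi 2^r/(2^m-1)$ and $\sigma=\sum_{r=0}^{m-1}e^{i\theta_r}$. The orbit of $e^{i\theta_0}$ and its complex conjugate have vectors $(\bar\sigma,\sigma)$ and $(\sigma,\bar\sigma)$, which are independent unless $\sigma$ is real or purely imaginary. The only negative sine is $\sin\theta_{m-1}=-\sin(\theta_0/2)>-\sin\theta_0$, so $\operatorname{Im}\sigma>0$. For $m=3$ we have $\operatorname{Re}\sigma=-1/2$. For $m\ge4$ we have $\operatorname{Re}\sigma\ge-1+\cos\frac{8\pi}{15}+\cos\frac{4\pi}{15}+\cos\frac{2\pi}{15}>0$.

The claim is proved. It lets us choose orbits with independent vectors one by one, in order of increasing period. It only remains to choose the orbits of periods $1$ and $2$ when $d\le3$.

For $d=2$ the orbit of period $2$ has $V=(-1,-1)\ne0$. If the other orbit is to be a fixed point, we take the point $0$. Its multiplier has gradient $(2,0)$ in $(a_0,\eps)$, while the $\eps$-derivative for the orbit of period $2$ is nonzero by~(\ref{deriv}).

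For $d=3$ and $\omega=e^{\pi i/4}$, the orbits $\{1\}$, $\{-1\}$, $\{i,-i\}$, $\{\omega,\omega^3\}$ have vectors
$$
(1,1,1),\qquad(1,-1,-1),\qquad(-2,0,0),\qquad i\sqrt2\,(0,-1,1).
$$
Omitting either the second or the third vector leaves a basis. This covers everything except $\bfm=(2,2,2)$.

In this last case write $f=\eps z^4+z^3+az+b$. For an orbit $\{x,y\}$ of period $2$ put $s=x+y$ and $p=xy$. The relations $(f(x)-f(y))/(x-y)=-1$, $f(x)+f(y)=s$ and $\lambda=f'(x)f'(y)$ give
\begin{equation}\label{two}
\begin{aligned}
p&=s^2+a+1+\eps(s^3-2sp),\\
0&=s^3-3sp+(a-1)s+2b+\eps(s^4-4s^2p+2p^2),\\
\lambda&=9p^2+3a(s^2-2p)+a^2+4\eps\big(3sp^2+a(s^3-3sp)\big)+O(\eps^2).
\end{aligned}
\end{equation}
For $\eps=0$ they reduce to
\begin{equation}\label{two0}
s^3+(a+2)s=b,\qquad \lambda=9s^4+3(5a+6)s^2+(2a+3)^2 .
\end{equation}
For $a=-2$, the equations~(\ref{two}) reduce modulo $\eps^2$ to
$$
s^3=b+\eps(s^4-3s^2+1),\qquad \lambda=9s^4-12s^2+1+\eps(-6s^5+34s^3-24s).
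$$
Take $g=z^3-2z+1$. Its three orbits of period $2$ correspond to the three roots of $s^3=1$ and have $\lambda\ne1$. Differentiating, we find
$$
\partial_a\lambda=4+3s^2,\qquad\partial_b\lambda=12s-8s^2,\qquad\partial_\eps\lambda=-10+12s-2s^2 .
$$
These three polynomials of degree two in $s$ are linearly independent. Hence their values at three distinct points form an invertible matrix.
\end{proof}

\section{Reduction of chains}\label{red_sec}
Let $K$ carry a non-archimedean absolute value that is trivial on $\bbQ$. The residue field is algebraically closed of characteristic zero. We denote reduction by a tilde, and write $x\equiv y$ if $|x-y|<1$. Hensel's lemma holds in $K$, since $K$ is algebraically closed.

By a disc we mean a closed disc with radius in $|K^*|$. A nonconstant polynomial maps a disc $B$ onto a disc. In coordinates where both are the unit disc, it has integral coefficients and a reduction of some degree $\delta\ge1$, called its degree on $B$. Reducing the derivative shows that $B$ contains exactly $\delta-1$ critical points, counted with multiplicity.

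We call a disc \emph{periodic} for a chain $h$ if some iterate of $h$ maps it onto itself with degree at least $2$. The images of a periodic disc are periodic and form a cycle. Reducing $h$ on the discs of such a cycle, we obtain a chain over the residue field, which we call a \emph{reduction} of $h$. Its length is a multiple of the length of $h$. These reductions are the polynomial case of rescaling limits~\cite{Ki}. The next lemma collects standard facts about them, and we include the proof.

\begin{lemma}\label{red_l}
(a) Every periodic orbit $O$ of $h$ with $|\lambda(O)|\le1$ lies in a cycle of periodic discs. If $\lambda(O)\not\equiv1$, it reduces to an orbit of the same period, with multiplier $\widetilde{\lambda(O)}$.

(b) If some periodic orbit of $h$ has a multiplier of absolute value greater than $1$, then the weights of the reductions of $h$, over all cycles of periodic discs, add up to at most $\kappa(h)-1$.
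\end{lemma}

\begin{proof}
(a) Let $z\in O$ have period $m$, and write $h^{\circ m}(z+u)=z+\lambda u+\sum_{j\ge2}b_ju^j$. Define $r$ by $\max_j|b_j|r^{j-1}=1$. Then the disc $|u|\le r$ is periodic. If $\lambda\not\equiv1$, then $z$ is the only fixed point of $h^{\circ m}$ in its residue class in this disc, so the period does not drop under reduction.

(b) Distinct periodic discs are disjoint. Indeed, discs that meet are nested, and a polynomial that maps $B$ onto itself with degree at least $2$ increases the radius of every disc strictly containing $B$. So the sum of the weights is the number of critical points of $h$ lying in periodic discs.

Suppose that this number is $\kappa(h)$. Then all critical points of the return polynomial $H$ have bounded orbits. Normalize $H=z^D+\sum_{j\le D-2}b_jz^j$ and put $\rho=\max|b_j|^{1/(D-j)}$. If $\rho\le1$, all periodic points and all multipliers are integral, contrary to the assumption. If $\rho>1$, choose $r\in K$ with $|r|=\rho$. The reduction of $r^{-D}H(rz)$ is monic, centered and different from $z^D$. It thus has at least two distinct roots, and hence a nonzero critical value. So $H$ has a critical point $c$ with $|H(c)|=\rho^D>\rho$. Since $|H(z)|=|z|^D$ for $|z|>\rho$, the orbit of $c$ is unbounded, a contradiction.
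\end{proof}

\section{Induction on the degree}\label{ind_sec}
In this section we prove Lemma~\ref{key_l}. Let $m_i$ be the period of $O_i$, with $m_1=m$, and write $\lambda_i=\lambda(O_i)$. We use Remark~\ref{gen_rem} to choose $f$ and the orbits. Recall also that a non-archimedean absolute value on a subfield of $K$ extends to $K$.

\subsection{Quadratic polynomials}
Take $f=z^2-1/(4t^2)$ with $t$ transcendental, and an absolute value that is trivial on $\bbQ$ and has $|t|<1$. Writing the points of an orbit of period $r$ as $y_i/(2t)$, $i\in\bbZ/r\bbZ$, we get
\begin{equation}\label{quad}
y_i^2=1+2ty_{i+1},\qquad\lambda=t^{-r}\prod y_i .
\end{equation}
Every solution has $y_i\equiv w_i=\pm1$, and by Hensel's lemma every word $w$ occurs exactly once. So orbits of period $r$ correspond to aperiodic cyclic words of length $r$. Since $y_i=w_i(1+tw_{i+1})+O(t^2)$, we have
\begin{equation}\label{quad_mult}
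\lambda=\pm t^{-r}\big(1+r\langle w\rangle t+O(t^2)\big),
\end{equation}
where $\langle w\rangle$ is the average of the letters of $w$.

For $O_1$ take the word $w^1$ with a single letter $-1$. For $O_2$ take the word $w^2$ with a single letter $+1$ if $m_2\ge2$, and $w^2=(-1)$ if $m_2=1$. Among aperiodic cyclic words of the respective lengths, $w^1$ is the only one with the largest average and $w^2$ is the only one with the smallest. Since $(m_1,m_2)\ne(2,2)$, we have $\Delta=\langle w^1\rangle-\langle w^2\rangle>0$.

The return polynomial of $h$ is quadratic. As $|\lambda_1|>1$, it is conjugate to $z^2-1/(4t'^2)$ with $|t'|<1$. Let $r_1,r_2$ be the periods of its orbits corresponding to $O_1',O_2'$, and let $\Delta'$ be the difference of the averages of their words. From $|t|^{m_i}=|t'|^{r_i}$ we get $r_i=\rho m_i$ and $|t|=|t'|^\rho$ for some $\rho>0$. Applying~(\ref{quad_mult}) to both polynomials, we find
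\begin{equation}\label{ratio}
\big(\lambda_1^{m_2}/\lambda_2^{m_1}\big)^2-1=2m_1m_2\Delta t+O(t^2)=2\rho m_1m_2\Delta't'+O(t'^2).
\end{equation}
Hence $|t|\le|t'|$, that is, $\rho\ge1$. But the period of $O_1'$ is $\ell\rho m_1\le m_1$, where $\ell$ is the length of $h$. So $\ell=\rho=1$.

Now~(\ref{ratio}) gives $t/t'\equiv\Delta'/\Delta\in\bbQ$, and~(\ref{quad_mult}) gives $(t/t')^{m_1}\equiv\pm1$. Thus $t/t'\equiv\pm1$. We are free to change the sign of $t'$, so we may assume that $t/t'\equiv1$ and $\Delta'=\Delta$. By extremality, the words of $O_1'$ and $O_2'$ are $w^1$ and $w^2$.

It remains to show that $t=t'$. Subtracting the equations~(\ref{quad}) for $O_1$ and $O_1'$ gives $|y_i-y_i'|\le|t-t'|$ for all $i$. Since the two multipliers are equal,
$$
\frac{|t-t'|}{|t'|}=\big|(t/t')^{m_1}-1\big|=\Big|\prod (y_i/y_i')-1\Big|\le|t-t'| .
$$
As $|t'|<1$, this forces $t=t'$. Lemma~\ref{key_l} is proved for $n=2$.

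\subsection{The step of induction}\label{step_sec}
Let $n=d+1\ge3$ and assume Lemma~\ref{key_l} in degree $d$, for all fields $K$. The case $\bfm=(2,2,2)$ is postponed to Section~\ref{exc_sec}. In all other cases we can number the orbits so that $m_1=m$ and, if $n=3$, so that $(m_1,m_2)\ne(2,2)$. Then a generic polynomial of degree $d$ has distinct orbits of periods $m_1,\dots,m_d$.

\medskip
\emph{Step 1: the choice of $f$.} Take $f=f_{a,\eps}$ from~(\ref{family}), with $a_0,\dots,a_{d-2},\eps$ algebraically independent over $\bbQ$. A general polynomial of degree $n$ takes the form~(\ref{family}) after moving a root of its $(d-1)$-st derivative to $0$ and rescaling, so $f$ is generic. Choose an absolute value that is trivial on $\overline\bbQ(a)$ and has $|\eps|<1$. Then $f$ preserves the unit disc, and its reduction $g$ is generic of degree $d$. By Hensel's lemma, the periodic orbits of $f$ in the unit disc correspond bijectively to those of $g$, with the same periods. We choose $O_1,\dots,O_d$ in the unit disc. Since $f$ has more orbits of period $m_n$ than $g$, we can choose $O_n$ outside it.

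A periodic point $z$ outside the unit disc satisfies $1<|z|\le|\eps|^{-1}$, because larger points escape. If $|\eps z|=1$, then $|f(z)|\le|z|<|z|^d$, which forces $\eps z\equiv-1$. So in all cases $f'(z)/z^{d-1}\equiv d+(d+1)\eps z$ is a unit, and
\begin{equation}\label{outside}
|f'(z)|=|z|^{d-1}>1 .
\end{equation}
In particular, $|\lambda_n|>1$.

\medskip
\emph{Step 2: $h$ has the same reduction.} The residues $\tilde\lambda_1,\dots,\tilde\lambda_d$ are multipliers of $g$, so any $d-1$ of them are algebraically independent over $\bbQ$. By Lemma~\ref{red_l}(a), each of $O_1',\dots,O_d'$ lies in a cycle of periodic discs of $h$. By Lemma~\ref{red_l}(b), the total weight of the reductions of $h$ is at most $\kappa(h)-1\le d-1$.

Suppose that these $d$ orbits do not all lie in one cycle of discs. Then the residues $\tilde\lambda_i$ belonging to each cycle are algebraically independent. By Remark~\ref{weight_rem}, their number is at most the weight of the corresponding reduction. Summing over the cycles gives $d\le d-1$, which is absurd.

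So $O_1',\dots,O_d'$ reduce to orbits of a single chain $\tilde h$ of weight at most $d-1$. These orbits have periods at most $m$ and multipliers $\tilde\lambda_1,\dots,\tilde\lambda_d$. By the inductive assumption over the residue field, $\tilde h$ has length one and is conjugate to $g$ by a map matching the marked orbits. Consequently $h$ has length one. Moreover $d-1=\kappa(\tilde h)\le\kappa(h)-1$, so $\deg h=d+1$.

In a suitable coordinate, then, $h$ has integral coefficients and reduces to $g$, and $O_i'$ has the same reduction as $O_i$ for $i\le d$. By Hensel's lemma, $h^{(d-1)}$ has a root $\beta\equiv0$, and there is $\alpha\equiv1$ with $\alpha^{d-1}h^{(d)}(\beta)=d!$. After conjugating by $z\mapsto\alpha z+\beta$ we have
$$
h=f_{a',\eps'},\qquad a'\equiv a,\qquad\eps'\equiv0 .
$$

\emph{Step 3: $h=f$.} For $i\le d$ choose $z_i\in O_i$ and $z_i'\in O_i'$ with $z_i\equiv z_i'$. Consider the $2d$ polynomial equations with integral coefficients
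$$
f_{a,\eps}^{\circ m_i}(z_i)=z_i,\qquad (f_{a,\eps}^{\circ m_i})'(z_i)=\lambda_i\qquad(1\le i\le d)
$$
in the $2d$ unknowns $a,\eps,z_1,\dots,z_d$, where the $\lambda_i$ are regarded as constants. The primed and the unprimed values are two integral solutions with the same reduction. The Jacobian of the reduced system is $\pm\prod(\tilde\lambda_i-1)$ times the determinant of Lemma~\ref{jac_l}, so it is nonzero. By uniqueness in Hensel's lemma, the two solutions coincide. Thus $h=f$ and $O_i'=O_i$ for $i\le d$. Finally $O_n'=O_n$, since for $n\ge3$ two distinct orbits of $f$ have algebraically independent multipliers.

\subsection{Three orbits of period two}\label{exc_sec}
Let $n=3$ and $\bfm=(2,2,2)$. The $\lambda_i$ are distinct and generate a field of transcendence degree $2$. So the orbits $O_i'$ are distinct, and $h$ has weight $2$ and length at most $2$. There are three cases.

Case (1): $h$ is a cubic polynomial and all $O_i'$ have period $2$. Write $f=z^3+az+b$. By~(\ref{two0}), the three values of $u=s^2$ are the roots of $u(u+a+2)^2=b^2$, and Newton's identities give
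$$
\sum\lambda_i=12a+27,\qquad\sum\lambda_i^2=162(a-2)b^2+\varphi(a)
$$
for some polynomial $\varphi$. As $a\ne2$, the multipliers determine $a$ and $b^2$. So $h$ is conjugate to $f$. The orbits match because the $\lambda_i$ are distinct.

Case (2): $h$ is a cubic polynomial and both periods $1$ and $2$ occur among the $O_i'$. Then $h$ is generic, and Section~\ref{step_sec} applies with $f$ and $h$ exchanged. It shows that $O_i$ and $O_i'$ have equal periods, a contradiction.

Case (3): the $O_i'$ correspond to three fixed points of the return polynomial $H$. Here $H$ is a cubic or is conjugate to $(z^2+\alpha)^2+\beta$. Let $e_j$ be the elementary symmetric functions of $1-\lambda_1,1-\lambda_2,1-\lambda_3$. If $H$ is a cubic, the holomorphic index formula gives $e_2=0$. The four fixed point multipliers of $(z^2+\alpha)^2+\beta$ add up to $12$, so for this polynomial the index formula gives $e_3+(\lambda_1+\lambda_2+\lambda_3-11)e_2=0$. Since $f$ is generic, one of these two relations would hold on all of $M^3_{\bfm}$. But both fail for $z^3$, where $\lambda_1=\lambda_2=\lambda_3=9$.

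This completes the proof of Lemma~\ref{key_l}.\qed

\subsection{Sharpness}
\begin{proof}[Proof of Theorem~\ref{fiber_th}(ii)]
Dominance is Theorem~\ref{old_th}. Let $d=n-1$ and assume $m_d\ge2$. Take $f$ and the absolute value as in Step~1 above. Choose $O_1,\dots,O_{d-1}$ inside the unit disc and $O_d$ outside it. Since $\tilde\lambda_1,\dots,\tilde\lambda_{d-1}$ are algebraically independent, the absolute values of nonzero elements of $\overline\bbQ(\lambda_1,\dots,\lambda_d)$ are integer powers of $|\lambda_d|$.

For $1<|z|<|\eps|^{-1}$ we have $|f(z)|>|z|$, so every periodic orbit outside the unit disc contains a point with $|z|=|\eps|^{-1}$. Exactly one fixed point lies outside the unit disc. By~(\ref{outside}), the sum $\sigma$ of the fixed point multipliers satisfies
$$
1<|\sigma|=|\eps|^{1-d}<|\lambda_d| .
$$
So $\sigma\notin\overline\bbQ(\lambda_1,\dots,\lambda_d)$. Since $\sigma$ is a function on $\mcM^n_\bfm$, and both $\sigma$ and $\Lambda$ are defined over $\bbQ$, the map $\Lambda$ is not birational.
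\end{proof}

\section{Irreducibility of the fibers}\label{irr_sec}
In this section we prove Theorem~\ref{fiber_th}(i). For cubic polynomials, Ingram~\cite{In} obtains irreducibility from a rational point on the generic fiber. We construct points at infinity that are rational in one multiplier at a time. Let $M^\circ\subset M^n_\bfm$ be the open set where the marked orbits are distinct, have the prescribed periods and have multipliers different from $1$. It is unramified over $\mcP^n$, hence smooth.

\begin{lemma}\label{point_l}
Let $k\le n-2$ and $1\le j\le k$. There are a finitely generated field $K_1\supset\bbC$ and a point of $M^\circ$ over the field of Puiseux series in $\tau$ with coefficients in $K_1(\lambda)$, where $\lambda$ is an indeterminate, with the following properties. At this point $\lambda_j=\lambda$. The multipliers $\lambda_i$, $i\ne j$, have no pole at $\tau=0$, and their values at $\tau=0$ lie in $K_1$ and are algebraically independent over $\bbC$.
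\end{lemma}

\begin{proof}
Put $D=n-2$ and $m=m_j$. If $D\ge2$, let $K_1$ be the function field of the space of polynomials $g\in\mcP^D$ with marked points of periods $m_i$, $i\neq j$. There are at most $D-1$ such points, so their multipliers are independent by Theorem~\ref{old_th}. Set
$$
t=\tau^{D^{m-1}},\qquad P(z)=t\,g(z/t),\qquad s_i=\tau^{D^{m-1}-D^{i-1}}\quad(1\le i\le m).
$$
If $D=1$, then $k=1$, and we set $K_1=\bbC$, $P(z)=z/\tau$ and $s_i=\tau^{m-i}$. In both cases $s_m=1$. For $i<m$, the ratio $s_i/s_{i+1}$ is a positive power of $\tau$, and $P(s_i\zeta)/s_{i+1}=\zeta^D+O(\tau)$. Consider
$$
f(z)=P(z)(1-z)^2+Az^2(3-2z)+Bz^2(z-1),
$$
which satisfies $f(1)=A$ and $f'(1)=B$.

We look for an orbit $s_1\zeta_1\mapsto\dots\mapsto s_m\zeta_m\mapsto s_1\zeta_1$ with $\zeta_m=1$ and with multiplier $\lambda$. Put $A=s_1\zeta_1$ and $B=s_1\beta$. The conditions on $\zeta_1,\dots,\zeta_{m-1},\beta$ are
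$$
\frac{f(s_i\zeta_i)}{s_{i+1}}=\zeta_{i+1}\quad(i<m),\qquad\beta\prod_{i<m}\frac{s_i}{s_{i+1}}f'(s_i\zeta_i)=\lambda .
$$
These equations are polynomial in $\tau$ and the unknowns. At $\tau=0$ they become $\zeta_i^D=\zeta_{i+1}$ and $\beta\prod_{i<m}D\zeta_i^{D-1}=\lambda$. The solution $\zeta_i=1$, $\beta=\lambda/D^{m-1}$ has an invertible Jacobian matrix, so it lifts to $K_1(\lambda)[[\tau]]$. The resulting orbit has period $m$, because its points have distinct orders in $\tau$.

If $D\ge2$, the polynomial $f(tw)/t$ reduces to $g(w)$ at $\tau=0$. So the marked orbits of $g$ lift to orbits of $f$, with the same periods and with the required multipliers. They do not contain the point $1$. Finally, $f$ has degree $n$, and its leading coefficient is a power of $\tau$ times $1+O(\tau)$. Hence $f$ can be made monic and centered after adjoining a root of $\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{fiber_th}(i)]
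By Theorem~\ref{old_th}, $\Lambda$ is dominant. Let $F=\bbC(\lambda_1,\dots,\lambda_k)$, and let $F'$ be the algebraic closure of $F$ in $\bbC(M^n_\bfm)$. Irreducibility of the general fiber is equivalent to $F'=F$. Let $R'$ be the integral closure of $R=\bbC[\lambda_1,\dots,\lambda_k]$ in $F'$. It defines an irreducible finite cover $Y\to\bbC^k$. Since $M^\circ$ is smooth, the elements of $R'$ are regular on $M^\circ$.

Fix $j$ and evaluate the elements of $R'$ at the point from Lemma~\ref{point_l}. They are integral over $R$, so the resulting series have no poles. Setting $\tau=0$ gives a homomorphism $R'\to K_1(\lambda)$. It is injective on $R$, hence on the integral extension $R'$. Thus $F'$ embeds into $K_1(\lambda)$, with $\lambda_j$ sent to $\lambda$ and the other $\lambda_i$ sent into $K_1$.

Let $K_0$ be the algebraic closure of $\bbC(\lambda_i:i\ne j)$ in $K_1$. Then $K_0(\lambda)$ is algebraically closed in $K_1(\lambda)$, so it contains $F'$. The extension $K_0(\lambda)/F$ corresponds to the product of a finite cover of $\bbC^{k-1}$ with the $\lambda_j$-line. Therefore every irreducible hypersurface in $\bbC^k$ over which $Y$ ramifies is invariant under translations in the $j$-th coordinate.

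This holds for every $j$, so there are no such hypersurfaces. Thus $Y$ is unramified outside an algebraic subset of $\bbC^k$ of codimension at least $2$. The complement of such a subset is simply connected. So the cover has degree one, and $F'=F$.
\end{proof}

\end{document}
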